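\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GamL}{\Gamma\mathrm{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Derangements and conjugacy classes]{Derangements in Affine Groups and the Number of Conjugacy Classes of a Finite Group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study conjugacy classes of derangements in primitive affine groups, and apply the results to Brauer's problem of bounding from below the number $k(G)$ of conjugacy classes of a finite group. We prove that $k(G)\ge c\log|G|/(\log\log\log|G|)^{10}$. The expected bound is $c\log|G|$, and earlier work came within a factor $(\log\log|G|)^{3+\epsilon}$ of it. We also prove that $k(G)$ grows faster than linearly with the chief length of $G$. This extends to all finite groups a phenomenon found by Jaikin-Zapirain for nilpotent groups.
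\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G$ be a finite group and let $k(G)$ be the number of its conjugacy classes. If $G$ acts transitively on a set, the elements with no fixed point are called derangements, and they form a union of classes. Counting classes and counting derangements are closely related. Fulman and Guralnick \cite{FG} use upper bounds on $k(G)$ for Chevalley groups to show that simple groups have many derangements, and they set aside the primitive groups of affine type. Here we argue in the opposite direction. We count classes of derangements in affine groups, and use the count to bound $k(G)$ from below for every finite group.

The question of such bounds is an old one. Landau \cite{La} showed in 1903 that only finitely many groups have a given number of classes. His method gives a lower bound of order $\log\log|G|$, and Problem 3 on Brauer's list of 1963 \cite{Br} asks for substantially better bounds. It is expected that $k(G)\ge c\log|G|$ for some constant $c>0$, and Bertram \cite{Be} asked whether $k(G)>\log_3|G|$ always holds. Examples of Kov\'acs and Leedham-Green \cite{KLG} show that no general bound can exceed $(\log|G|)^3$.

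Pyber \cite{Py} proved that $k(G)\ge c\log|G|/(\log\log|G|)^8$. Keller \cite{Ke} lowered the exponent to $7$, and to $1$ for solvable groups. The strongest general result known to us is due to Baumeister, Mar\'oti and Tong-Viet.

\begin{theorem}\cite{BMT}
For each $\epsilon>0$ there is $c>0$ such that
$k(G)\ge c\log|G|/(\log\log|G|)^{3+\epsilon}$
for all finite groups $G$ of order at least $3$.
\end{theorem}

For nilpotent groups a logarithmic bound is elementary, and Jaikin-Zapirain went beyond it.

\begin{theorem}\cite{JZ}\label{jz}
There is $c>0$ such that every finite nilpotent group $G$ of order at least $8$ satisfies
$k(G)\ge c\log|G|\cdot\log\log|G|/\log\log\log|G|$.
\end{theorem}

Our main result removes the power of $\log\log|G|$ from the general bound. It is new even for solvable groups.

\begin{theorem}\label{main}
There is $c>0$ such that every finite group $G$ of order at least $16$ satisfies
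$$k(G)\ge \frac{c\,\log|G|}{(\log\log\log|G|)^{10}}.$$
\end{theorem}

We do not reach the bound $c\log|G|$ itself. In \S\ref{remarks} we describe the groups which remain to be understood.

A group with $m$ chief factors has more than $m$ classes. The main step towards Theorem \ref{main} is to improve this trivial bound by almost a factor $\log m$. Up to the exponent in the denominator, the next result extends the $p$-group case of Theorem \ref{jz} to all finite groups.

\begin{theorem}\label{chief}
There is $c>0$ such that every finite group $G$ of chief length $m\ge4$ satisfies
$$k(G)\ge \frac{c\,m\log m}{(\log\log m)^{32}}.$$
\end{theorem}

Both theorems rest on a result about derangements. A sharply $2$-transitive group has a single class of derangements (see \cite{BT}), so the number of such classes need not grow with the degree. We show that an affine group with few of them has bounded dimension over some field.

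\begin{theorem}\label{affine}
There is a constant $n_0$ with the following property. Let $X$ be a primitive affine permutation group of sufficiently large degree $D$, having at most $2^{(\log D)^{1/15}}$ conjugacy classes of derangements. Then $X\le \mathrm{A}\GamL_n(q)$ with $D=q^n$ and $n\le n_0$, and a point stabilizer in $X$ has at least $D^{1/(2n_0)}$ conjugacy classes.
\end{theorem}

The proofs depend on the classification of finite simple groups. We have not tried to optimize the exponents.

Here is an outline of the argument. Put $k=k(G)$. By known results we may assume that almost all of $G$ lies in a normal $p$-subgroup $P$. Each chief factor $V$ inside $P$ supplies $G$ with one class for each class of derangements of $V\rtimes(G/P)$ whose $p$-part is a translation. If there are at least $\log|V|$ of these, the factor pays for itself. Theorem \ref{affine} leads to $\log|V|=O(\log k)$ for the other factors. So we must save a factor of about $\log k$ in their number.

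The saving comes from elements of large order. Suppose that $y$ centralizes an element near the bottom of a long abelian section $A$ of $P$. As a rule $y$ has few fixed points on $A$. It therefore has long Jordan blocks, and so it has large order. Since $y$ commutes with its powers, its class is smaller than one would otherwise expect. This can be done at about $\log k$ different scales, and each class of $G$ is used at only a few of them. The $p'$-part of $y$ is an obstacle, because we control the Jordan blocks only on its fixed space. We overcome this by showing that very few $p'$-parts can occur.

Several of the ideas have a history. Counting classes one chief factor at a time is the method of \cite{Py}, and the principle that a linear group with few orbits has many classes is central to \cite{Ke}. The analysis of primitive linear groups in \S\ref{affinesec} follows a standard pattern; see for instance \cite{Gar}. Jordan block estimates on abelian sections are a familiar tool for $p$-groups, and the saving that we look for was suggested by Theorem \ref{jz}, although we do not use that theorem.

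The paper is arranged as follows. In \S\ref{classes} we introduce the classes of derangements to be counted. Theorem \ref{affine} is proved in \S\ref{affinesec}. In \S\ref{fixed} we bound the number of $p'$-parts, and in \S\ref{abelian} we count chief factors in a normal $p$-subgroup. Theorems \ref{main} and \ref{chief} are deduced in \S\ref{general}, and \S\ref{remarks} contains some closing remarks.

Throughout, groups are finite and logarithms are to base $2$. Implied constants are absolute, and ``large'' means larger than a suitable absolute constant.

\section{Classes of Derangements}\label{classes}

Fix a prime $p$ and write $k_{p'}(G)$ for the number of classes of $p'$-elements of $G$. This number does not increase on passing to a quotient. If $H$ has index $d$ in $G$, then
\begin{equation}\label{index}
k_{p'}(H)\le d\,k_{p'}(G) \quad\text{and}\quad k_{p'}(G)\le d\,k_{p'}(H),
\end{equation}
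and the same holds for $k$ (see \cite{Ga} and \cite[Lemma 9.2]{FG}). The first inequality follows by summing centralizer orders, and the second by inducing irreducible modules in characteristic $p$.

Let $V$ be a nonzero finite $\F_pQ$-module for a group $Q$. Define
$$\kappa(Q,V)=\sum_z k_{p'}(Q_z),$$
where $z$ runs over representatives of the orbits of $Q$ on $V\setminus\{0\}$ and $Q_z$ is the stabilizer. This is the number of classes of $V\rtimes Q$ whose $p$-part is a nontrivial translation. Such elements are derangements on $V$, since their $p$-parts are. By a \emph{fixed vector} we always mean a nonzero one.

The following facts are immediate from the definition and \eqref{index}.

\begin{lemma}\label{basic}
Put $\kappa=\kappa(Q,V)$.
\begin{enumerate}
\item $Q$ has at most $\kappa$ orbits on $V\setminus\{0\}$.
\item At most $\kappa$ classes of $p'$-elements of $Q$ have a fixed vector on $V$.
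\item $\kappa(Q/C_Q(V),V)\le\kappa$.
\item $k_{p'}(Q)\le\kappa|V|$.
\end{enumerate}
\end{lemma}

If $P$ is a normal $p$-subgroup of $G$, then it centralizes every chief factor of $G$ inside $P$. So these factors are irreducible modules for $G/P$.

\begin{lemma}\label{sum}
Let $P$ be a normal $p$-subgroup of $G$ and let $Q=G/P$. Then $\sum_V\kappa(Q,V)<k(G)$, where $V$ runs over the factors inside $P$ of a chief series through $P$.
\end{lemma}

\begin{proof}
Write $V=M/N$. For $1\ne z\in V$, the group $C_{G/N}(z)$ maps onto $Q_z$, so it has at least $k_{p'}(Q_z)$ classes of $p'$-elements. Multiplying these by $z$, we obtain at least $\kappa(Q,V)$ classes of $G/N$ with $p$-part in $V\setminus\{1\}$. They lift to classes of $G$ with $p$-part in $M\setminus N$. The sets $M\setminus N$ for different factors are disjoint and do not contain the identity.
\end{proof}

\section{Affine Groups}\label{affinesec}

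In this section $V$ is a nonzero finite vector space over $\F_p$ and $H\le\GL(V)$. We put $N=\log|V|$ and $\kappa=\kappa(H,V)$.

We first show that a large alternating or classical group inside $H$ forces $\kappa$ to be large. Both proofs use the following remark. An abelian $p'$-subgroup $B$ has a common eigenvector over $\overline{\F}_p$, so it has a subgroup with cyclic quotient all of whose elements have a fixed vector on $V$.

\begin{lemma}\label{alt}
If $H$ has a composition factor $A_t$ with $t$ large, then $\kappa\ge2^{t^{1/3}}$.
\end{lemma}

\begin{proof}
Let $\pi$ be the set of odd primes $\ell\le\sqrt t$ other than $p$, and let $M$ be their product. Then $|\pi|\ge t^{1/3}$, and the primes in $\pi$ have sum at most $t/2$. So $A_t$ contains $(\Z/M)^2$.

Choose a subgroup $X$ of $H$ which is minimal subject to having $(\Z/M)^2$ as a quotient. The kernel lies in the Frattini subgroup of $X$, so $X$ is nilpotent. For $\ell\in\pi$ its Sylow $\ell$-subgroup is noncyclic of odd order, and hence contains $(\Z/\ell)^2$. Thus $H$ itself contains $(\Z/M)^2$. By the remark above, every divisor of $M$ is the order of an element with a fixed vector. Now apply Lemma \ref{basic}(2).
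\end{proof}

\begin{lemma}\label{classical}
There is a constant $m_0$ with the following property. Suppose that $H$ has a component $S$ which is a classical group over $\F_{q_0}$, with natural module of dimension $m>m_0$. Then $\kappa\ge q_0^{m/10}$.
\end{lemma}

\begin{proof}
The numbers $(q_0^a-1)/(q_0-1)$ for two consecutive values of $a$ are coprime. So we may choose $a\in\{\lfloor m/5\rfloor-1,\lfloor m/5\rfloor\}$ such that $M=(q_0^a-1)/(q_0-1)$ is prime to $p$. The simply connected group of the same type maps onto $S$ and contains $\SL_a(q_0)\times\SL_a(q_0)$ in the natural way. Let $B\cong(\Z/M)^2$ be the product of two Singer subgroups of these factors. At least $M$ elements of $B$ have a fixed vector on $V$.

Suppose that $b,b'\in B$ have images which are conjugate in $H$. An element of $H$ which conjugates a noncentral element of $S$ into $S$ normalizes $S$. Hence the images of $b$ and $b'$ in $S/Z(S)$ are conjugate under an automorphism. By the description of these automorphisms \cite[Theorem 2.1.4]{KL}, the eigenvalues of $b'$ on the natural module are obtained from those of $b$ by applying a field automorphism, possibly inverting, and multiplying by one of at most $m$ scalars. Given $b$, this allows at most $4m\log q_0$ multisets of eigenvalues. An element of $B$ is specified by two of its eigenvalues, one for each factor. So there are at most $4m^3\log q_0$ possibilities for $b'$. Therefore
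$$\kappa\ge \frac{M}{4m^3\log q_0}\ge\frac{q_0^{m/5-3}}{4m^3\log q_0},$$
and this is at least $q_0^{m/10}$ when $m$ is large.
\end{proof}

Next we note that, in bounded dimension, a group with few orbits has many classes. By Jordan's theorem there is a number $J(n)$ such that every finite $p'$-subgroup of $\GL_n(\overline{\F}_p)$ has an abelian subgroup of index at most $J(n)$.

\begin{lemma}\label{bounded}
Let $q$ be a power of $p$. If $Y\le\GamL_n(q)$ has at most $r$ orbits on the nonzero vectors of $\F_q^n$, then
$$k_{p'}(Y)\ge\frac{q-1}{J(n)\,n!\,r\,(\log q)^2}.$$
\end{lemma}

\begin{proof}
The group $Y_0=Y\cap\GL_n(q)$ has at most $r\log q$ orbits on nonzero vectors. Let $U$ be a Sylow $p$-subgroup of $Y_0$ and let $W$ be its fixed space, which is a nonzero $\F_q$-subspace. By Sylow's theorem in the stabilizer of a vector, two vectors of $W$ which are conjugate under $Y_0$ are conjugate under $N_{Y_0}(U)$. So a complement to $U$ in $N_{Y_0}(U)$ has at most $r\log q$ orbits on $W\setminus\{0\}$. It follows that $Y_0$ has an abelian $p'$-subgroup $B$ of order at least $(q-1)/(J(n)r\log q)$.

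Since $B$ is diagonalizable, at most $n!$ of its elements have a given characteristic polynomial. The characteristic polynomials of elements conjugate in $Y$ differ by an automorphism of $\F_q$. So each class of $Y$ meets $B$ in at most $n!\log q$ elements.
\end{proof}

\begin{prop}\label{primitive}
There is a constant $n_0$ with the following property. If $H$ is a primitive irreducible linear group, $N$ is large and $\kappa\le2^{N^{1/7}}$, then $H\le\GamL_n(q)$ with $|V|=q^n$ and $n\le n_0$.
\end{prop}

\begin{proof}
Choose $q$ as large as possible with $H\le\GamL_n(q)$ and $|V|=q^n$. Assume that $n$ is large; we seek a contradiction.

Put $H_0=H\cap\GL_n(q)$, and let $Z$ be the group of scalars in $H_0$. Let $M$ be a normal subgroup of $H$ contained in $H_0$. By primitivity, $V$ is a homogeneous $\F_qM$-module. The center of the $\F_q$-algebra generated by $M$ is thus a field normalized by $H$, and so it equals $\F_q$. Hence the constituents of $V$ for $M$ are faithful and absolutely irreducible. In particular $M\le Z$ if $M$ is abelian.

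The Fitting subgroup $F$ of $H_0$ is a $p'$-group with center $Z$. It has class at most $2$, for otherwise the penultimate nontrivial term of its lower central series would be abelian and not central. So $|F:Z|$ is the square of the dimension of a constituent, and $|F:Z|\le n^2$. Now $F$ is generated by $Z$ and at most $2\log n$ further elements. An automorphism of $F$ which centralizes $Z$ has at most $n^4$ possible values at each of them. So there are at most $n^{8\log n}$ such automorphisms.

Let $S_1,\dots,S_s$ be the components of $H_0$. A constituent for their product is a tensor product of absolutely irreducible $\F_qS_j$-modules, each of dimension at least $2$. So $s\le\log n$, and each $S_j$ is an absolutely irreducible subgroup of $\GL_{n_j}(q)$ for some $n_j\le n$. Simple groups are $2$-generated, so $|\mathrm{Aut}(S_j)|\le|S_j|^2$. The centralizer of $FS_1\cdots S_s$ in $H_0$ is $Z$, and we obtain
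$$\log|H|\le2\log q+9(\log n)^2+2\sum_j\log|S_j|.$$
On the other hand $|H|\ge(|V|-1)/\kappa$, so $\log|H|\ge0.9N=0.9\,n\log q$. Since $n$ is large, some component $S$ satisfies
\begin{equation}\label{bigS}
\log|S|\ge\frac{n\log q}{4\log n}\ge\frac{N}{4\log N}.
\end{equation}
In particular $|S|$ is large.

If $S/Z(S)=A_t$, then $\log|S|\le t^2$, and Lemma \ref{alt} gives $\log\kappa\ge(\log|S|)^{1/6}$. If $S$ is classical with $m>m_0$, then $\log|S|\le m^2\log q_0$, and Lemma \ref{classical} gives $\log\kappa\ge(\log|S|)^{1/2}/10$. In both cases \eqref{bigS} shows that $\log\kappa>N^{1/7}$, contrary to hypothesis.

So $S$ is of Lie type and of bounded rank over some field $\F_{q_0}$, and $\log|S|=O(\log q_0)$. If $q_0$ is prime to $p$, then $n\ge(q_0-1)/2$ by the Landazuri--Seitz bounds \cite[Theorem 5.3.9]{KL}. If $q_0$ is a power of $p$, then $n\ge2^{\log q_0/\log q}$ by \cite[5.4.6 and 5.4.7]{KL}. Either way $\log|S|=O(\log q\log n)$, which contradicts \eqref{bigS}.
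\end{proof}

Since $\kappa$ is at most the number of classes of derangements in $V\rtimes H$, the next result contains Theorem \ref{affine}.

\begin{theorem}\label{linear}
Suppose that $H$ is irreducible, $N$ is large and $\kappa\le2^{N^{1/15}}$. Then $H\le\GamL_n(q)$ with $|V|=q^n$ and $n\le n_0$, and $k(H)\ge|V|^{1/(2n_0)}$.
\end{theorem}

\begin{proof}
If $H$ is primitive, this follows from Proposition \ref{primitive} and Lemma \ref{bounded}. So suppose that $H$ permutes the summands of $V=V_1\oplus\cdots\oplus V_d$ transitively, where $d\ge2$ and the stabilizer of $V_1$ induces a primitive group $H_1$ on $V_1$.

First assume that $d\ge\sqrt N$. Looking at the supports of vectors, we see that $H$ has at most $\kappa+1$ orbits on the subsets of the set of summands. Babai and Pyber \cite{BP} proved that a permutation group of degree $d$ with no composition factor $A_t$ for $t>t_0\ge4$ has at least $2^{cd/t_0}$ orbits on subsets, where $c>0$ is absolute. Take $t_0=\sqrt d$. Either $\kappa+1\ge2^{c\sqrt d}$, or Lemma \ref{alt} gives $\kappa\ge2^{d^{1/6}}$. Both are impossible, since $d\ge\sqrt N$.

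Now assume that $d<\sqrt N$, so that $\log|V_1|>\sqrt N$. We have $\kappa(H_1,V_1)\le\kappa$, and $2/15<1/7$. By Proposition \ref{primitive}, $H_1\le\GamL_n(q)$ with $n\le n_0$ and $\log q>\sqrt N/n_0$. Fix $0\ne z\in V_1$ and let $Y$ be the stabilizer of $V_2$ in $H_z$. An element of $H$ which sends $z+v$ to $z+v'$, where $v,v'\in V_2\setminus\{0\}$, preserves the pair $\{V_1,V_2\}$. It follows that $Y$ has at most $2\kappa$ orbits on $V_2\setminus\{0\}$. Also $k_{p'}(Y)\le d\,k_{p'}(H_z)\le d\kappa$ by \eqref{index}. Applying Lemma \ref{bounded} to the group induced by $Y$ on $V_2$, we get $q=O(d\kappa^2(\log q)^2)$. This is false for large $N$.
\end{proof}

\section{Elements with Fixed Vectors}\label{fixed}

A group may have many irreducible modules for which $\kappa$ is small. We now show that few classes have a fixed vector on any of them.

\begin{prop}\label{fewclasses}
Let $L$ be large and put $\mu=\log L$. Let $\cV$ be a set of irreducible $\F_pQ$-modules $V$ with
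$$\kappa(Q,V)\le L\quad\text{and}\quad\mu^{15}\le\log|V|\le L.$$
Then the number of classes of $p'$-elements of $Q$ which have a fixed vector on some member of $\cV$ is at most $2^{O(\mu^4)}$.
\end{prop}

\begin{proof}
We may assume that $\cV$ is nonempty. Let $K$ be the intersection of the kernels of its members. Choose $V_0,\dots,V_t\in\cV$, with $t$ minimal, whose kernels $K_0,\dots,K_t$ intersect in $K$.

We claim that $t\le\mu$. For $1\le i\le t$ put $M_i=\bigcap_{j\ne i}K_j$. The groups $M_i/K$ are nontrivial normal subgroups of $Q/K$, and they generate their direct product inside $K_0/K$. Each $M_i/K$ embeds as a normal subgroup of the irreducible group $Q/K_i$, so it is not a $p$-group. Hence $K_0$ meets at least $2^t$ classes of $p'$-elements of $Q$. They all have fixed vectors on $V_0$, and so $2^t\le L$.

Theorem \ref{linear} applies to each $Q/K_i$. So $\bar Q=Q/K$ has a normal subgroup $\bar Q_0$ of index at most $I=L^{\mu+1}$ which embeds in $\GL_n(\overline{\F}_p)$, where $n\le n_0(\mu+1)$. Note that $I$ and $n!$ are at most $2^{O(\mu^2)}$.

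Let $x\in Q$ be a $p'$-element with a fixed vector on some $V\in\cV$, and let $\bar x$ be its image in $\bar Q$. Every power of $x$ fixes that vector, so $\langle x\rangle$ meets at most $L$ classes of $Q$. Thus $\langle\bar x\rangle\cap\bar Q_0$ meets at most $LI$ classes of $\bar Q_0$, and it meets each of them in at most $n!$ elements. So $\bar x$ has order at most $LI^2n!=2^{O(\mu^2)}$. Moreover, every $p'$-element of $xK$ has a fixed vector on $V$. So at most $L$ classes of $p'$-elements of $Q$ lie over the class of $\bar x$.

It now suffices to prove the following. If $a$ is prime to $p$ and has $w$ distinct prime divisors, and $X\le\bar Q$, then the solutions of $x^a=1$ in $X$ form at most
\begin{equation}\label{solutions}
\bigl(I(n!)^2\bigr)^{w}a^n
\end{equation}
classes. Indeed, we need only consider $a\le2^{O(\mu^2)}$, and then $w=O(\mu^2)$ and \eqref{solutions} is at most $2^{O(\mu^4)}$.

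To prove \eqref{solutions}, choose the $\ell$-part of $x$ up to conjugacy for one prime $\ell$, and continue in its centralizer. This reduces us to the case where $a$ is a power of $\ell$, and then by Sylow's theorem to the case where $X$ is an $\ell$-group. Now $X\cap\bar Q_0$ is monomial, so it has an abelian subgroup of index at most $n!$. By the Chermak--Delgado theorem \cite[Theorem 1.41]{Is} it has a characteristic abelian subgroup $D$ of index at most $(n!)^2$. This $D$ is normal in $X$ and has rank at most $n$.

Suppose that $x^a=1$. The solutions in the coset $xD$, up to conjugacy by $D$, correspond to the elements of $\ker(1+x+\dots+x^{a-1})/[D,x]$, the kernel being taken in $D$. This group has exponent dividing $a$ and rank at most $n$, so it has order at most $a^n$. There are at most $I(n!)^2$ cosets, and \eqref{solutions} follows.
\end{proof}

\section{Normal $p$-Subgroups}\label{abelian}

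In this section $k$ is a large integer, and
$$\lambda=\log k,\qquad L=\lambda^6,\qquad\mu=\log L.$$
We consider a group $G$ with a normal $p$-subgroup $P$ and quotient $Q=G/P$ such that
\begin{equation}\label{hyp}
k(G)\le k\quad\text{and}\quad\log|Q|\le\lambda^5/2.
\end{equation}
These conditions are inherited by $G/N$ for any normal subgroup $N$ of $G$ inside $P$. The \emph{length} of a normal section of $G$ is the number of chief factors of $G$ in it. The length of $P$ is less than $k$. A normal section $W$ of $G$ inside $P$ which is centralized by $P$ consists of at most $k$ orbits, each of size at most $|Q|$. So
\begin{equation}\label{width}
\log|W|\le\lambda^5\le L.
\end{equation}

Let $\cS$ be a set of classes of $p'$-elements of $Q$. A chief factor $V$ inside $P$ will be called an \emph{$\cS$-factor} if every class of $p'$-elements with a fixed vector on $V$ belongs to $\cS$. Our aim is the following bound.

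\begin{prop}\label{count}
Suppose that $|\cS|\le R$, where $L\le R\le2^{\sqrt\lambda}$. Then the number of $\cS$-factors in a chief series through $P$ is
$$O\bigl(k\,\mu^2(\log R)^2/\lambda\bigr).$$
\end{prop}

Most of the work concerns an abelian normal subgroup $A$ of $G$ inside $P$, which we write additively. For $y\in G$, let $o(y)$ be the order of $yA$ in $G/A$. Since $C_G(y)$ contains both $y$ and $C_A(y)$,
\begin{equation}\label{cent}
|C_G(y)|\ge o(y)\,|C_A(y)|.
\end{equation}
As usual $\Omega_i(B)$ denotes the set of elements of $B$ killed by $p^i$.

We first show that little is lost by assuming that $A$ has small exponent. From now on put $e=4\lceil\mu\rceil+12$.

\begin{lemma}\label{exponent}
The length of $p^eA$ is at most $k/L$.
\end{lemma}

\begin{proof}
Let $a\ge1$ and let $Z$ be the set of elements of order $p^{2a}$ in $p^{2a}A$. We claim that $|C_G(y)|\ge p^a|C_Z(y)|$ for all $y\in G$. This follows from \eqref{cent} if $o(y)\ge p^a$. So suppose that $o=o(y)<p^a$, and that $y$ fixes an element $z=p^{2a}z_0$ of $Z$. Put $w=(1+y+\dots+y^{o-1})z_0$. Then $w\in C_A(y)$ and $p^{2a}w=oz$, so $w$ has order greater than $p^{3a}$. Hence $\Omega_{2a}(C_A(y))$ has index at least $p^a$ in $C_A(y)$. This subgroup contains $C_Z(y)$, and the claim follows.

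Averaging over $y$, we find that $G$ has at most $k/p^a$ orbits on $Z$. Multiplication by $p^{2a-1}$ maps $Z$ onto the nonzero elements of $\Omega_1(p^{4a-1}A)$. So $\Omega_1(p^iA)$ has length at most $k/2^a$ whenever $i\ge4a$. The length of $p^eA$ is the sum of the lengths of the groups $\Omega_1(p^iA)$ with $i\ge e$. It is therefore at most $\sum_{a\ge e/4}4k/2^a\le k/L$.
\end{proof}

For the next two lemmas assume that $p^eA=0$, and let $\cS$ and $R$ be as in Proposition \ref{count}. Let
$$A=A_0>A_1>\dots>A_m=0$$
be part of a chief series of $G$, and put $V_t=A_{t-1}/A_t$. For a class $s$ of $p'$-elements of $Q$ and $0\le t\le m$, define
$$F_s(t)=\sum_{i\le t}\log|C_{V_i}(s)|,$$
where $C_{V_i}(s)$ is the fixed space of any element of $s$. By \eqref{width}, $F_s$ increases by at most $L$ at each step, and $F_s(m)\le kL$.

Put $\tau=k/(RL)$. Let $\cT$ be the set of indices $t$ such that $V_t$ is an $\cS$-factor and $F_s(t)\ge\tau$ for every $s$ with a fixed vector on $V_t$. If $s$ has a fixed vector on $V_t$, then $F_s$ increases by at least $1$ at step $t$. So each $s\in\cS$ excludes at most $\tau$ indices from $\cT$, and
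\begin{equation}\label{late}
A\text{ contains at most }|\cT|+k/L\text{ $\cS$-factors.}
\end{equation}

Let $y\in G$, and let $s$ be the class of the $p'$-part of $yP$. For integers $0\le u<v\le m$, we say that $y$ \emph{controls} the interval $(u,v]$ if
\begin{equation}\label{control}
F_s(v)\ge\tau\quad\text{and}\quad\frac{F_s(v)}{e\,o(y)}\le F_s(v)-F_s(u)+2\lambda.
\end{equation}
This depends only on the class of $yA$ in $G/A$. The next lemma is the key estimate.

\begin{lemma}\label{window}
For $0\le u<v\le m$,
$$|\cT\cap(u,v]|\le\frac1k+\sum_y\frac1{o(y)},$$
where $y$ runs over representatives of the classes of $G$ which control $(u,v]$.
\end{lemma}

\begin{proof}
Classes of $G/A_v$ lift to classes of $G$ with the same image in $G/A$. So we may factor out $A_v$ and assume that $A_v=0$. Put $B=A_u$. For each $t\in\cT\cap(u,v]$ choose one class of $G$ inside $A_{t-1}\setminus A_t$, and let $Z\subseteq B$ be the union of these classes. By the orbit counting lemma,
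$$|\cT\cap(u,v]|=\frac1{|G|}\sum_{y\in G}|C_Z(y)|.$$
Since $G$ has at most $k$ orbits on $A$, the elements $y$ with $|C_A(y)|>k^2|C_B(y)|$ contribute at most $1/k$ to the right side.

Let $y$ be any other element with $C_Z(y)\ne\emptyset$. We show that $y$ controls $(u,v]$. Let $y_p$ and $y_{p'}$ be its $p$-part and $p'$-part, and let $s$ be the class of $y_{p'}P$. Then $s$ has a fixed vector on $V_t$ for some $t\in\cT\cap(u,v]$, and so $F_s(v)\ge\tau$.

Put $X=C_A(y_{p'})$. By coprime action,
$$\log|X|=F_s(v)\quad\text{and}\quad\log|X\cap B|=F_s(v)-F_s(u).$$
Since $p^eX=0$, we have $\log|\Omega_1(X)|\ge F_s(v)/e$. The element $y_p$ acts on the vector space $\Omega_1(X)$ with order at most $o(y)$, so its Jordan blocks have size at most $o(y)$. Its fixed vectors lie in $C_A(y)$. Hence
$$\frac{F_s(v)}{e\,o(y)}\le\log|C_A(y)|\le\log|C_B(y)|+2\lambda\le F_s(v)-F_s(u)+2\lambda,$$
as required.

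Finally, $|C_Z(y)|\le|C_G(y)|/o(y)$ by \eqref{cent}. So the whole class of $y$ contributes at most $1/o(y)$.
\end{proof}

We now apply Lemma \ref{window} to intervals of many different lengths.

\begin{lemma}\label{scales}
$|\cT|=O\bigl(k\,\mu(\log R)^2/\lambda\bigr)$.
\end{lemma}

\begin{proof}
Let $h$ run over the powers of $2$ with $\sqrt k\le h\le k$. There are at least $\lambda/3$ of them. For each $h$, partition $(0,m]$ into at most $2k/h$ intervals of length at most $h$, and let $n(y,h)$ be the number of these which are controlled by $y$. Summing Lemma \ref{window} over all the intervals for all $h$ gives
\begin{equation}\label{summed}
\frac\lambda3\,|\cT|\le1+\sum_y\frac1{o(y)}\sum_hn(y,h),
\end{equation}
where $y$ runs over representatives of the classes of $G$. So it is enough to prove that, for each $y$,
\begin{equation}\label{claim}
\sum_hn(y,h)=O\bigl(e\,o(y)(\log R)^2\bigr).
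\end{equation}

Write $o=o(y)$ and let $s$ be as in \eqref{control}. The sum in \eqref{claim} is at most $\sum_h2k/h\le4\sqrt k$. Since $R\le2^{\sqrt\lambda}$, we have $\tau/(4e\lambda)\ge4\sqrt k$. So we may assume that $o\le\tau/(4e\lambda)$. If $y$ controls $(u,v]$, then $2\lambda\le F_s(v)/(2eo)$, and therefore
\begin{equation}\label{growth}
F_s(v)-F_s(u)\ge\frac{F_s(v)}{2eo}\ge\frac{\tau}{2eo}.
\end{equation}
We consider three ranges of $h$.

If $h<\tau/(2eoL)$, then $n(y,h)=0$, because the left side of \eqref{growth} is at most $hL$.

The values $h\ge k/o$ contribute at most $\sum_{h\ge k/o}2k/h\le4o$.

There remain at most $1+\log(2eRL^2)=O(\log R)$ values of $h$. Fix one of them, and consider the values of $F_s$ at the right ends of the successive intervals controlled by $y$. They lie between $\tau$ and $kL=\tau RL^2$. By \eqref{growth}, each is at least $1+1/(2eo)$ times the one before. Hence $n(y,h)\le1+2eo\log(RL^2)=O(eo\log R)$. This proves \eqref{claim}.
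\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
By the Jordan--H\"older theorem, the number in question does not depend on the chief series. Let $\gamma_j$ be the $j$th term of the lower central series of $P$, and note that $\gamma_k=1$. By \eqref{width}, each $\gamma_j/\gamma_{j+1}$ has length at most $L$. So with $j_0=\lceil k/L^2\rceil$, the group $P/\gamma_{j_0}$ has length at most $k/L$.

The rest of $P$ is covered by $O(\mu)$ sections $\gamma_j/\gamma_{2j}$ with $j=2^ij_0$. Each is an abelian normal subgroup $A$ of $G/\gamma_{2j}$. Apply Lemma \ref{exponent} to $A$, and then apply \eqref{late} and Lemma \ref{scales} to $A/p^eA$. This shows that $A$ contains $O(k\mu(\log R)^2/\lambda)$ $\cS$-factors. Summing over the sections completes the proof.
\end{proof}

\section{General Groups}\label{general}

We now prove Theorems \ref{main} and \ref{chief}. Let $G$ be a finite group and put $k=k(G)$. By Landau's theorem we may assume that $k$ is large, since finitely many groups can be absorbed in the constant $c$. Define $\lambda$, $L$ and $\mu$ as in \S\ref{abelian}.

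We need two known results. The second was first proved by Pyber \cite{Py} with a larger exponent.

\begin{theorem}\label{known}
\begin{enumerate}
\item \cite{Ke} There is $\beta>0$ such that $k(X)\ge|X|^\beta$ for every solvable group $X$ with trivial Frattini subgroup.
\item \cite{BMT} If $X$ has no nontrivial solvable normal subgroup, then $\log|X|=O((\log k(X))^4)$.
\end{enumerate}
\end{theorem}

Let $F$ be the Fitting subgroup of $G$ and let $S$ be the largest solvable normal subgroup. Then $\log|G:S|=O(\lambda^4)$ by (2). Since $k(S)\le k|G:S|$, part (1) gives $\log|S:\Phi(S)|=O(\lambda^4)$. As $\Phi(S)\le F$, we conclude that
$$\log|G:F|=O(\lambda^4).$$
In particular $\log|G:F|\le\lambda^5/2$. Every chief factor $V$ inside $F$ is centralized by $F$, so it satisfies $\log|V|\le\lambda^5$ as in \eqref{width}.

For each prime $\ell$, let $m_\ell$ be the length of $O_\ell(G)$. Counting the classes of $G$ inside $F$ gives $\prod_\ell(m_\ell+1)\le k$. So at most $\lambda$ primes have $m_\ell>0$, and at most one has $m_\ell>\sqrt k$. Thus we can choose a prime $p$ such that $N=O_{p'}(F)$ has length at most $\lambda\sqrt k$, and then $\log|N|\le\lambda^6\sqrt k$. The group $G/N$, with $P=F/N$ and $Q=G/F$, satisfies \eqref{hyp}.

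We divide the chief factors $V$ inside $P$ into three types.

\begin{enumerate}
\item[(I)] $\kappa(Q,V)>L$. By Lemma \ref{sum} there are at most $k/L$ such factors. They contribute at most $k\lambda^5/L=k/\lambda$ to $\log|G|$.

\item[(II)] $\kappa(Q,V)\le L$ and $\log|V|<\mu^{15}$. If there is a factor of this type, then $k_{p'}(Q)\le2^{\mu^{15}}L$ by Lemma \ref{basic}(4). Apply Proposition \ref{count} with $\cS$ the set of all classes of $p'$-elements of $Q$. It shows that there are $O(k\mu^{32}/\lambda)$ such factors. They contribute $O(k\mu^{47}/\lambda)$ to $\log|G|$.

\item[(III)] $\kappa(Q,V)\le L$ and $\log|V|\ge\mu^{15}$. Let $\cS$ be the set of classes of $p'$-elements with a fixed vector on some factor of this type. By Proposition \ref{fewclasses}, $|\cS|\le2^{O(\mu^4)}$. By Proposition \ref{count}, there are $O(k\mu^{10}/\lambda)$ such factors. Theorem \ref{linear} applies to $Q/C_Q(V)$, which has at most $k$ classes, so $\log|V|\le2n_0\lambda$ for each of them.
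\end{enumerate}

\begin{proof}[Proof of Theorem \ref{chief}]
Adding the three counts to the lengths of $G/F$ and $N$, we get $m=O(k\mu^{32}/\lambda)$. The theorem is clear if $k\ge m^2$. Otherwise $m<k<m^2$, so $\lambda\ge\log m$ and $\mu=O(\log\log m)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The groups $G/F$ and $N$ and the factors of types (I) and (II) together contribute $O(k\mu^{47}/\lambda)$ to $\log|G|$. Hence
\begin{equation}\label{final}
\log|G|=O(k\mu^{47}/\lambda)+\sum_{V\text{ of type (III)}}\log|V|.
\end{equation}
The sum has $O(k\mu^{10}/\lambda)$ terms, each at most $2n_0\lambda$. So $\log|G|=O(k\mu^{10})$. The theorem is clear if $k\ge\log|G|$. Otherwise $\mu=6\log\log k\le6\log\log\log|G|$, and the theorem follows.
\end{proof}

\section{Remarks}\label{remarks}

The first term on the right of \eqref{final} is negligible compared with $k$. So only the factors of type (III) stand between Theorem \ref{main} and a positive answer to Bertram's question for large groups. More precisely, \eqref{final} and the count in (III) give the following.

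\begin{cor}
There is $c>0$ with the following property. Let $G$ be a sufficiently large group with $k=k(G)\le\log|G|$. Then $G$ has an abelian chief factor $V$ with
$$\log|V|\ge c\log k/(\log\log k)^{10},$$
on which it induces a subgroup of $\GamL_n(q)$, where $|V|=q^n$ and $n\le n_0$, with at most $(\log k)^6$ orbits on nonzero vectors.
\end{cor}

The case to keep in mind is a Frobenius group whose kernel is a $p$-group and whose complement is transitive on the nonzero elements of every chief factor in the kernel.

Much of the loss in Theorem \ref{main} comes from crude estimates, but the factor $e$ in \eqref{control} seems to be a real obstacle. If $\zeta$ is a root of unity of order $p^r>1$, then multiplication by $\zeta$ has exactly $p$ fixed points on $\Z[\zeta]/p^e$, whatever the value of $e$. So the Jordan block estimate takes no account of the exponent of $A$. To reach $c\log|G|$ by our method, one would have to show that the elements counted in Lemma \ref{window} rarely act in this way. We have not been able to do so.

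\end{document}
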